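\documentclass[a4paper,11pt]{amsart}
\usepackage[text={440pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\K}{\mathbf K}
\newcommand{\uu}{\mathbf u}
\newcommand{\id}{\mathsf{Id}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Permeability of a dilute random bed]{The permeability of a dilute random bed of spheres obeys Childress's expansion}
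\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the drag coefficient of Stokes flow through a random bed of fixed spheres of small volume fraction $\phi$ is
\[
1+\tfrac{3}{\sqrt2}\,\phi^{1/2}+\tfrac{135}{64}\,\phi\log\phi+O(\phi).
\]
The square root was predicted by Brinkman, and the logarithm by Childress in 1972. The result covers the Boolean model and the hard-sphere gas. The proof expands the corrector in Glauber derivatives, as Gu and Zhao do for percolation. Since the Taylor expansion in the density diverges here, the perturbed corrector equations are solved around a \emph{screened} operator, and are closed by a variational argument that tolerates clusters and voids.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}
Darcy's law states that the mean velocity of a slow viscous flow through a porous medium is proportional to the mean pressure gradient. A basic model of the medium is a bed of fixed spheres. Let $\cX$ be a stationary point process in $\R^3$ of intensity $n$, place a unit ball at each of its points, and set $\phi:=4\pi n/3$. Given a unit vector $e$, the \emph{corrector} $\uu$ is the stationary solution of
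\begin{equation}\label{eq.cell}
-\Delta\uu+\nabla p=e,\quad \nabla\cdot\uu=0\quad\text{outside the balls},\qquad \uu=0\quad\text{in the balls}.
\end{equation}
The \emph{permeability} is the symmetric matrix such that $\K e=\E[\uu]$. We take its variational form as the definition:
\begin{equation}\label{eq.K}
e\cdot\K e:=\sup_{v\in\cV(\cX)}\E\big[2e\cdot v-|\nabla v|^2\big].
\end{equation}
Here $\cV(\cX)$ is the space of stationary divergence-free fields that vanish in the balls and satisfy $\E[|v|^2+|\nabla v|^2]<\infty$. See Beliaev and Kozlov \cite{BK} for the derivation of Darcy's law in random media, and Rubinstein and Torquato \cite{RT} for variational principles.

An isolated sphere in a unit stream feels the Stokes force $6\pi$. Thus $(6\pi n\K)^{-1}$, called the \emph{drag coefficient}, should tend to the identity as $\phi\to0$. Its corrections are delicate because each sphere creates a disturbance that decays only like $|x|^{-1}$. For cubic arrays, Hasimoto \cite{Has} found a correction of order $\phi^{1/3}$. For random beds, Brinkman \cite{Bri} argued that the other spheres screen the disturbance at distance $\phi^{-1/2}$, which gives the correction $\frac3{\sqrt2}\phi^{1/2}$. Childress \cite{Chi} resummed the divergent series of reflections and found the further term $\frac{135}{64}\phi\log\phi$. Howells \cite{How} and Hinch \cite{Hin} derived the same expansion by closing hierarchies of averaged equations; see also Kim and Russel \cite{KR}. These derivations are formal.

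The rigorous results that we know concern the leading order. Variational bounds that are sharp at this order go back to Doi \cite{Doi}; see also \cite{RT}. Brinkman's equation was derived as a dilute limit in random media by Rubinstein \cite{Rub}, and by Giunti and H\"ofer \cite{GH} under weak assumptions. The dilute Darcy regime was treated by Allaire \cite{All} for periodic media and by Giunti \cite{Giu} for random media. H\"ofer and Jansen \cite{HJ} obtained rates and Gaussian fluctuations in the Brinkman limit. Dilute expansions with controlled remainder are known for the effective conductivity and viscosity, notably through the work of Duerinckx and Gloria \cite{DG1,DG2}, but no screening occurs in those problems. We are not aware of a proof of either correction to the permeability of a random bed.

Our theorem establishes both corrections, for the following class of beds.

\begin{definition}\label{def.thin}
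Let $A\geq1$, and let $\cP$ be a Poisson process of intensity $\lambda$ in $\R^3$. We call $\cX$ an \emph{$A$-thinning} of $\cP$ if there is a point process $\cZ\subset\cP$ such that:
\begin{enumerate}
\item $(\cX,\cP,\cZ)$ is jointly stationary and $\cP\setminus\cZ\subset\cX\subset\cP$;
\item the intensity of $\cZ$ is at most $A\lambda^2$;
\item the restrictions of $(\cP,\cZ)$ to two sets at distance larger than $A$ are independent.
\end{enumerate}
\end{definition}

\begin{thm}\label{thm.main}
For every $A\geq1$ there exist $\lambda_0>0$ and $C<\infty$ such that, for every $A$-thinning $\cX$ of a Poisson process of intensity $\lambda\in(0,\lambda_0]$,
\begin{equation}\label{eq.main}
\left|(6\pi n\K)^{-1}-\Big(1+\frac3{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\log\phi\Big)\id\right|\leq C\phi .
\end{equation}
\end{thm}

Two comments are in order. First, the class contains the Boolean model $\cX=\cP$, in which balls may overlap. It also contains the Mat\'ern hard-core processes and the equilibrium hard-sphere gas at low activity; see Section~\ref{subsec.examples}. No isotropy of $\cX$ is assumed.

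Second, we do not identify the coefficient of $\phi$. According to \cite{Chi,How,Hin}, it depends on the pair distribution and on the exact flow past two spheres. Theorem~\ref{thm.main} contains all the terms that precede it.

\subsection{A sketch of proof}

\subsubsection{Outline}
Let $\kappa\approx\sqrt{6\pi\lambda}$ be the inverse screening length, defined precisely in \eqref{eq.kappa}. We prove that
\begin{equation}\label{eq.target}
e\cdot\K e=\kappa^{-2}+\frac{15}{16}\log\frac1\kappa+O(1),
\end{equation}
from which \eqref{eq.main} follows. There are three steps.
\begin{enumerate}
\item Construct an explicit approximation $u$ of $\kappa^2\uu$.
\item Modify $u$ near the balls so that it becomes admissible in \eqref{eq.K}.
\item Bound the residual of the modified field against all admissible fields.
\end{enumerate}
The errors in the last two steps enter \eqref{eq.K} quadratically. The argument also controls the corrector itself and gives the following limit theorem. It is a stationary counterpart of the fluctuation result in \cite{HJ}, and it confirms the relative size $\phi^{1/4}$ of the velocity fluctuations used in the dispersion theory of Koch and Brady \cite{KB}.

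\begin{thm}\label{thm.clt}
Fix $A$ and $e$, and set $\kappa_0:=\sqrt{6\pi n}$. Along any family of $A$-thinnings with $\lambda\to0$, the random vector $\kappa_0^{-1/2}(\kappa_0^2\uu(0)-e)$ converges in law to a centered Gaussian vector with covariance $\frac1{20}(\id+7e\otimes e)$.
\end{thm}

\subsubsection{Perturbed corrector equations}
Gu and Zhao \cite{GZ} proved that the diffusivity of supercritical percolation is smooth, building on \cite{DG1,DG2,GGMN}. We take up their use of Glauber derivatives, and our argument resembles theirs in three respects. The corrector is organized by its Glauber derivatives, which satisfy equations with sources of lower degree. The estimates sum squares over the added points, which is the $\ell^1$-$L^2$ structure. Finally, degenerate geometry is treated locally, at the price of random weights that are absorbed by higher integrability.

Here the Glauber derivative $D_z$ adds a sphere at $z$. Around the Stokes operator its first approximation has size $|x-z|^{-1}$, which is not square integrable, so the $\ell^1$-$L^2$ estimate fails already at the first degree.

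\subsubsection{New inputs}
We split the force exerted by the spheres into its compensator and a centered part, and move the compensator into the operator. This turns $-\Delta$ into $-\Delta+\kappa^2$. The value of $\kappa$ is fixed by requiring the Glauber derivative to cancel the incident flow on the added sphere. This is Brinkman's self-consistency condition, and the resulting hierarchy is a pathwise version of those in \cite{Chi,How,Hin}. Each degree now gains a factor $\kappa^{1/2}$, and two degrees suffice. The logarithm arises from three passages between the same two spheres.

The Stokes system has no maximum principle, and the bed contains both clusters and large voids. We treat clusters by cutting off a local vector potential. We treat voids with Dyson's inequality \cite{Dys,LY} on Voronoi cells. In the variational argument, higher integrability is needed only for the explicit field $u$. For this reason we need neither Meyers' estimate nor the multiscale partitions of \cite{GZ}.

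\subsection{Organization of paper}
Section~\ref{sec.pre} collects the tools. Section~\ref{sec.corr} constructs $u$ and computes the logarithmic term. Section~\ref{sec.cluster} makes $u$ admissible, and Section~\ref{sec.weight} estimates the residual. Both theorems are proved in Section~\ref{sec.end}. Appendix~\ref{sec.index} lists the notation.

\section{Preliminaries}\label{sec.pre}

\subsection{Notations}
We write $B_r(z)$ for the open ball, $B_r:=B_r(0)$, $Q:=[0,1)^3$ and $\br x:=(1+|x|^2)^{1/2}$. Let $\sigma_z$ be the uniform probability measure on $\partial B_1(z)$, and $\sigma:=\sigma_0$. The norm of $L^p(\Omega)$ is $\norm{\cdot}_p$; for a stationary field it refers to the value at the origin. The constants in $\lesssim$ and $O(\cdot)$ depend only on $A$ and on the displayed exponents. Throughout, $\lambda$ is small in terms of $A$. Note that $\lambda-A\lambda^2\leq n\leq\lambda$.

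\subsection{Point processes}\label{subsec.examples}
For $\cX=\cP$, take $\cZ=\emptyset$. The Mat\'ern processes only delete points that have another point of $\cP$ within distance $2$. Taking these points as $\cZ$, Definition~\ref{def.thin} holds with $A=|B_2|$.

For the hard-sphere gas we use the construction of \cite{FFG}. Let particles be born at rate $\lambda\,dx\,ds$, with independent exponential lifetimes of mean one. Accept a particle if, at its birth, no accepted living particle lies within distance $2$. When $\lambda|B_2|<1$ this rule is well defined, and the accepted particles alive at time $0$ form the hard-sphere Gibbs process $\cX$ of activity $\lambda$. Let $\cP$ consist of all particles alive at time $0$. Let $\cZ\subset\cP$ consist of those that had, at birth, another living particle within distance $2$, accepted or not. Again Definition~\ref{def.thin} holds with $A=|B_2|$.

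\subsection{Stationary fields}
We work on a probability space carrying $(\cX,\cP,\cZ)$, on which translations act measurably and preserve the measure. Stationary objects are equivariant under this action. Let $\cV$ be the space of stationary fields $v\in H^1_{\rm loc}(\R^3;\R^3)$ with $\nabla\cdot v=0$ and $\norm v_2+\norm{\nabla v}_2<\infty$. Thus $\cV(\cP)\subset\cV(\cX)\subset\cV$. By conditioning on $\cX$ and Jensen's inequality, \eqref{eq.K} depends only on the law of $\cX$.

We use the bound $\norm{v(y)-v(0)}_2\leq|y|\norm{\nabla v}_2$ and the mass transport principle: if $F_z\geq0$ is a function attached equivariantly to each $z\in\cP$, then
\begin{equation}\label{eq.mt}
\E\Big[\sum_{z\in\cP}F_z(0)\Big]=\E\Big[\sum_{z\in\cP\cap Q}\int_{\R^3}F_z\Big].
\end{equation}

\begin{lemma}\label{lem.test}
Let $F,g$ be stationary fields with finite second moments. Let $\mu=\sum_{z\in\cP}c_z\sigma_z$ be a stationary vector measure with $\sum_{z\in\cP\cap Q}|c_z|\in L^2(\Omega)$. If $-\nabla\cdot F+g=\mu$ almost surely, then for all $v\in\cV$,
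\[
\E[F:\nabla v+g\cdot v]=\br{\mu,v}:=\E\Big[\sum_{z\in\cP\cap Q}c_z\cdot(\sigma*v)(z)\Big].
\]
\end{lemma}
\begin{proof}
Take $\theta\in C_c^\infty(\R^3)$ with $\int\theta=1$, test the equation with $\theta v$, and take expectations. All terms are integrable by the trace and Cauchy--Schwarz inequalities. The term containing $\nabla\theta$ vanishes by stationarity, since $\int\nabla\theta=0$. The right side gives $\br{\mu,v}$ by \eqref{eq.mt}.
\end{proof}

\subsection{Perturbation on environment}
For a function $F$ of $\cP$ and a finite set $S\subset\R^3$, set
\[
F^S:=F(\cP\cup S),\qquad D_zF:=F^{\{z\}}-F,\qquad D_S:=\prod_{z\in S}D_z .
\]
Then $F^S=\sum_{S'\subset S}D_{S'}F$. Let $I_1,I_2$ be the first two Wiener--It\^o integrals with respect to the compensated process $\cP-\lambda\,dx$. The following facts can be found in \cite[Chapters 4, 12 and 18]{LP}.
\begin{itemize}
\item \emph{Mecke formula.} Summing over distinct points,
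\[
\E\sum_{z_1,\dots,z_k\in\cP}F(z_1,\dots,z_k)=\lambda^k\int\E\big[F^{\{z_1,\dots,z_k\}}(z_1,\dots,z_k)\big]\,dz_1\cdots dz_k.
\]
\item \emph{Isometry.} The integrals $I_1,I_2$ are centered and mutually orthogonal, with $\E[I_1(g)I_1(g')]=\lambda\int gg'$ and $\E[I_2(g)^2]\leq2\lambda^2\iint g^2$.
\item \emph{Derivatives.} $D_zI_1(g)=g(z)$ and $D_zI_2(g)=I_1(g(z,\cdot))+I_1(g(\cdot,z))$.
\item \emph{Poincar\'e inequality.} $\operatorname{Var}F\leq\lambda\int\E|D_zF|^2\,dz$.
\end{itemize}
If $g\in L^2(\R^6)$ has compact support in its first variable, then
\begin{equation}\label{eq.path}
I_2(g)=\sum_{z\in\cP}I_1(g(z,\cdot))(\cP\setminus\{z\})-\lambda\int I_1(g(z,\cdot))\,dz .
\end{equation}
This is the definition for compactly supported $g$, and both sides are continuous in $L^1(\Omega)$ under approximation in $L^2(\R^6)$. Identities involving $D_z$ hold for almost every $z$, which is all that the Mecke formula requires. By stationarity we often write them at $z=0$.

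The next estimate is a variant of one in \cite{LPS}.
\begin{lemma}\label{lem.four}
For every $F=F(\cP)\in L^2(\Omega)$,
\[
\norm F_4\lesssim\norm F_2+\Big(\lambda\int\norm{D_zF}_4^2\,dz\Big)^{1/2}+\Big(\lambda\int\norm{D_zF}_4^4\,dz\Big)^{1/4}.
\]
In particular, $\norm{I_1(g)}_4\lesssim\lambda^{1/2}\norm g_{L^2}+\lambda^{1/4}\norm g_{L^4}$.
\end{lemma}
\begin{proof}
Truncation does not increase $|F|$ or $|D_zF|$, so we may assume that $F$ is real and bounded. Since $D_z(F^2)=2FD_zF+(D_zF)^2$, the Poincar\'e inequality for $F^2$ gives
\[
\norm F_4^4\leq\norm F_2^4+8\norm F_4^2\,\lambda\int\norm{D_zF}_4^2\,dz+2\lambda\int\norm{D_zF}_4^4\,dz .
\]
Young's inequality concludes the proof.
\end{proof}

\subsection{The screened kernel}
Let $G_\kappa$ be the matrix with Fourier transform $(\id-\hat\xi\otimes\hat\xi)/(|\xi|^2+\kappa^2)$, where $\hat\xi=\xi/|\xi|$. With $P(x):=x/(4\pi|x|^3)$, it satisfies, for $c\in\R^3$,
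\begin{equation}\label{eq.fund}
(-\Delta+\kappa^2)G_\kappa c+\nabla(P\cdot c)=c\,\delta_0,\qquad\nabla\cdot(G_\kappa c)=0 .
\end{equation}
Its explicit form is classical \cite{How}:
\begin{gather*}
G_\kappa(x)=\frac{a_1(\kappa|x|)\,\id+a_2(\kappa|x|)\,\hat x\otimes\hat x}{8\pi|x|},\\
a_1(s)=\frac{2(1+s+s^2)e^{-s}-2}{s^2},\qquad a_2(s)=\frac{6-2(3+3s+s^2)e^{-s}}{s^2}.
\end{gather*}
We set
\[
H:=\sigma*G_\kappa,\qquad M:=\sigma*\sigma*G_\kappa,\qquad t:=\frac{12\pi\kappa}{1-e^{-2\kappa}}=6\pi\big(1+\kappa+O(\kappa^2)\big).
\]
The matrices $H$ and $M$ are symmetric and even in $x$. From now on, $\kappa$ is the unique positive solution of
\begin{equation}\label{eq.kappa}
\kappa^2=\lambda t,\qquad\text{that is,}\qquad12\pi\lambda=\kappa(1-e^{-2\kappa}).
\end{equation}
In particular $\lambda\asymp\kappa^2$. The function $h(x):=\br x^{-1}(1+\kappa|x|)^{-2}$ satisfies
\begin{equation}\label{eq.h}
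\lambda\int h^2\lesssim\kappa,\qquad\int h^3\lesssim\log\frac1\kappa,\qquad\int h^4+\int\br x^{-2}h^2\lesssim1 .
\end{equation}

\begin{lemma}\label{lem.kernel}
The following properties hold.
\begin{enumerate}
\item $|H|+|M|\lesssim h$ and $|\nabla H|\lesssim\br x^{-1}h$.
\item $M(0)=t^{-1}\id$ and $\norm{H-t^{-1}\id}_{W^{1,\infty}(B_1)}\lesssim\kappa^2$.
\item $t^2\int e\cdot M^3e=\frac{15}{16}\log\frac1\kappa+O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions $a_1,a_2$ are entire, with $a_1=1-\frac43s+O(s^2)$ and $a_2=1+O(s^2)$ at the origin. Thus, for $\kappa|x|\leq2$,
\begin{equation}\label{eq.Gexp}
G_\kappa=G_0-\frac\kappa{6\pi}\id+R_\kappa,\qquad|R_\kappa|\lesssim\kappa^2|x|,\qquad|\nabla R_\kappa|\lesssim\kappa^2,
\end{equation}
where $G_0=(\id+\hat x\otimes\hat x)/(8\pi|x|)$. The explicit form also gives
\[
|G_\kappa|+|x||\nabla G_\kappa|\lesssim|x|^{-1}(1+\kappa|x|)^{-2}.
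\]

\textit{Step 1: properties (1) and (2).} Up to the factor $6\pi$, $\sigma*G_0$ is Stokes's solution for a translating sphere. It is Lipschitz and equals $\id/(6\pi)$ in $B_1$. Together with \eqref{eq.Gexp}, this proves the bounds on $H$ for $|x|\leq2$, and the second part of (2). For $|x|\geq2$ we average the bound on $G_\kappa$. Averaging once more gives the bound on $M$. Since $\sigma$ has Fourier transform $\sin|\xi|/|\xi|$,
\[
M(0)=\frac{\id}{3\pi^2}\int_0^\infty\frac{\sin^2r}{r^2+\kappa^2}\,dr=t^{-1}\id .
\]

\textit{Step 2: property (3).} The regions $|x|\leq4$ and $|x|\geq\kappa^{-1}$ contribute $O(1)$ by (1). In between, $M=G_0+O(\kappa+|x|^{-2})$. Hence $M^3-G_0^3=O(\kappa|x|^{-2}+|x|^{-4})$, which contributes $O(1)$. We have $(\id+\hat x\otimes\hat x)^3=\id+7\hat x\otimes\hat x$, whose spherical average is $\frac{10}3\id$. Therefore
\[
\int e\cdot M^3e=\frac{4\pi}{(8\pi)^3}\cdot\frac{10}3\log\frac1\kappa+O(1)=\frac5{192\pi^2}\log\frac1\kappa+O(1).
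\]
Multiplying by $t^2=36\pi^2+O(\kappa)$ proves (3).
\end{proof}

\section{Perturbed corrector equations}\label{sec.corr}
In this section we construct the approximate corrector. All the objects depend on $\cP$ only.

\subsection{Chaos expansion}
Define
\begin{equation}\label{eq.u}
\begin{split}
u_1(x)&:=-t\,I_1\big(z\mapsto H(x-z)e\big),\\
u_2(x)&:=t^2\,I_2\big((z,y)\mapsto H(x-z)M(z-y)e\big),
\end{split}
\qquad u:=e+u_1+u_2 .
\end{equation}
Since $H\in H^1(\R^3)$ has divergence-free columns, these fields belong to $\cV$, and their gradients are obtained by differentiating $H$. Moreover $\E[u]=e$. The force assigned to a sphere added at $z$ is
\[
f(z):=t\big(e+\sigma*u_1(z)\big)=te-t^2I_1\big(M(z-\cdot)e\big).
\]
For $z\in\cP$ let $f_z:=f(z)(\cP\setminus\{z\})$, and set
\begin{equation}\label{eq.nurho}
\nu:=\sum_{z\in\cP}f_z\sigma_z,\qquad\rho:=\kappa^2(\sigma*\sigma*u_1-u_1-u_2).
\end{equation}
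The Mecke formula and $D_yf(z)=-t^2M(z-y)e$ show that $\sum_{z\in\cP\cap Q}|f_z|\in L^2(\Omega)$.

\begin{prop}\label{prop.eq}
For every $v\in\cV$,
\begin{equation}\label{eq.weak}
\E[\nabla u:\nabla v]=\E[(\kappa^2e+\rho)\cdot v]-\br{\nu,v}.
\end{equation}
\end{prop}
\begin{proof}
By Newton's theorem, $\sigma*P$ vanishes in $B_1$ and equals $P$ outside, so it is square integrable. Define a stationary field $p\in L^2(\Omega)$ by the formula for $u_1+u_2$, with $H$ replaced by the row vector $(\sigma*P)^{\mathsf T}$.

Let $\zeta\in C_c^\infty(\R^3;\R^3)$. The maps $I_1,I_2$ are bounded and linear, so they commute with integration in $x$. By \eqref{eq.fund} and then \eqref{eq.path},
\begin{align*}
\int\nabla u:\nabla\zeta&+\kappa^2(u-e)\cdot\zeta-p\,\nabla\cdot\zeta\\
&=-tI_1(e\cdot\sigma*\zeta)+t^2I_2\big((\sigma*\zeta)(z)\cdot M(z-y)e\big)\\
&=-\sum_{z\in\cP}f_z\cdot(\sigma*\zeta)(z)+\lambda\int f\cdot(\sigma*\zeta).
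\end{align*}
By \eqref{eq.kappa}, $\lambda\,\sigma*f=\kappa^2(e+\sigma*\sigma*u_1)$. Hence $-\Delta u+\nabla p=\kappa^2e+\rho-\nu$ almost surely. Apply Lemma~\ref{lem.test} with $F=\nabla u-p\,\id$; the pressure drops out because $\nabla\cdot v=0$.
\end{proof}

\subsection{$\ell^1$-$L^2$ estimates}
Differentiating \eqref{eq.u} gives the perturbed corrector equations in integrated form:
\begin{equation}\label{eq.D}
\begin{split}
D_zu(x)&=-H(x-z)f(z)+\beta_z(x),\qquad\beta_z(x):=t^2I_1\big(H(x-\cdot)M(\cdot-z)e\big),\\
D_yD_zu(x)&=t^2\big(H(x-z)+H(x-y)\big)M(z-y)e .
\end{split}
\end{equation}
All higher derivatives vanish. The first term of $D_zu$ is the flow created by the added sphere, and $\beta_z$ is its reflection on the other spheres.

\begin{lemma}\label{lem.moments}
We have
\begin{equation}\label{eq.mom}
\norm{u_1}_2\lesssim\kappa^{1/2},\qquad\norm{\nabla u_1}_2+\norm{\nabla u_2}_2+\norm{u_2}_4\lesssim\kappa,
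\end{equation}
and
\begin{equation}\label{eq.rho}
\norm\rho_2\lesssim\kappa^3,\qquad|\E[\rho\cdot u]|\lesssim\kappa^4 .
\end{equation}
Moreover, for a set $S$ of $k\geq1$ points and any $x$,
\begin{equation}\label{eq.crude}
\norm{u^S(x)}_2+\norm{\nabla u^S(x)}_2\lesssim k^2 .
\end{equation}
\end{lemma}
\begin{proof}
\textit{Step 1: second moments.} The isometry, Lemma~\ref{lem.kernel} and \eqref{eq.h} give
\[
\norm{u_1}_2^2\lesssim\kappa,\qquad\norm{\nabla u_1}_2^2\lesssim\kappa^2,\qquad\norm{u_2}_2^2\lesssim\kappa^2,\qquad\norm{\nabla u_2}_2^2\lesssim\kappa^3 .
\]
They also show that the fields in \eqref{eq.D} and their gradients are bounded in $L^2(\Omega)$, uniformly in $x,y,z$. The formula $u^S=\sum_{S'\subset S}D_{S'}u$ has $O(k^2)$ nonzero terms, which proves \eqref{eq.crude}.

\textit{Step 2: fourth moment.} By Lemma~\ref{lem.four} and \eqref{eq.h}, $\norm{I_1(g)}_4\lesssim\kappa^{1/2}$ whenever $|g|$ is bounded by a fixed multiple of a sum of two translates of $h$. One of $|x-y|$ and $|y-z|$ is at least $|x-z|/2$, so
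\[
h(x-y)h(y-z)\lesssim h(x-z)\big(h(x-y)+h(y-z)\big).
\]
Since $D_zu_2(x)=t^2H(x-z)I_1(M(z-\cdot)e)+\beta_z(x)$, we obtain
\[
\norm{D_zu_2(x)}_4\lesssim\kappa^{1/2}h(x-z).
\]
A second application of Lemma~\ref{lem.four} yields
\[
\norm{u_2}_4\lesssim\kappa+\Big(\kappa\lambda\int h^2\Big)^{1/2}+\Big(\kappa^2\lambda\int h^4\Big)^{1/4}\lesssim\kappa .
\]

\textit{Step 3: the bulk residual.} The first bound in \eqref{eq.rho} follows from $\norm{\sigma*\sigma*u_1-u_1}_2\leq2\norm{\nabla u_1}_2$. By stationarity and orthogonality of the chaoses,
\[
\E[\rho\cdot u]=-\kappa^2\big(\norm{u_1}_2^2-\norm{\sigma*u_1}_2^2+\norm{u_2}_2^2\big).
\]
Finally, $\norm{u_1}_2^2-\norm{\sigma*u_1}_2^2=\E\int|u_1-\sigma*u_1(0)|^2\,d\sigma$ lies between $0$ and $\norm{\nabla u_1}_2^2$.
\end{proof}

\subsection{The boundary values}
The choice of $t$ makes $u$ almost vanish on a typical sphere. The remaining error is correlated with the force on that sphere, and this correlation produces the logarithm.

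\begin{prop}\label{prop.bdry}
We have
\begin{equation}\label{eq.bdry}
\E\norm{u^{\{0\}}}_{H^1(B_1)}^2\lesssim\kappa^2,
\end{equation}
and
\begin{equation}\label{eq.log}
\br{\nu,u}=-\frac{15}{16}\kappa^4\log\frac1\kappa+O(\kappa^4).
\end{equation}
\end{prop}
\begin{proof}
By \eqref{eq.D} and the definition of $f$,
\begin{equation}\label{eq.split}
u^{\{0\}}=\big(u_1-\sigma*u_1(0)\big)+\big(t^{-1}\id-H\big)f(0)+u_2+\beta_0 .
\end{equation}

\textit{Step 1: proof of \eqref{eq.bdry}.} We estimate the four terms in $L^2(\Omega;H^1(B_1))$. The first is $O(\kappa)$ by the Poincar\'e inequality in $B_1$ and \eqref{eq.mom}. The second is $O(\kappa^2)$ by Lemma~\ref{lem.kernel}(2). The third is $O(\kappa)$ by \eqref{eq.mom}. For the fourth, if $x\in B_1$ then
\[
\norm{\beta_0(x)}_2^2+\norm{\nabla\beta_0(x)}_2^2\lesssim\lambda\int h^4\lesssim\kappa^2 .
\]

\textit{Step 2: proof of \eqref{eq.log}.} Integrate \eqref{eq.split} against $\sigma$. The first two terms vanish exactly, because $\sigma*H(0)=M(0)=t^{-1}\id$. Thus
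\[
\sigma*u^{\{0\}}(0)=\sigma*u_2(0)+t^2I_1(M^2e).
\]
By the Mecke formula, $\br{\nu,u}=\lambda\E[f(0)\cdot\sigma*u^{\{0\}}(0)]$. Since $f(0)=te-t^2I_1(Me)$, only the first chaos contributes:
\[
\br{\nu,u}=-\lambda^2t^4\int e\cdot M^3e=-\kappa^4\,t^2\int e\cdot M^3e .
\]
Lemma~\ref{lem.kernel}(3) finishes the proof.
\end{proof}

\section{Cluster decomposition}\label{sec.cluster}
We now remove the values of $u$ on the balls while keeping the divergence equal to zero. For isolated spheres we use \eqref{eq.bdry}. For the others, the crude bound \eqref{eq.crude} suffices because they are rare. A similar separation, with a different construction, appears in \cite{GH}.

There is a bounded linear map
\[
\Psi:\{v\in H^1(B_1;\R^3):\nabla\cdot v=0\}\longrightarrow H^2_0(B_2;\R^3),\qquad\curl\Psi v=v\ \text{ in }B_1 .
\]
Indeed, the regularized Poincar\'e operator of \cite{CM} gives a potential in $H^2(B_1)$, which we extend and cut off. By translation and scaling we obtain, for $R\geq1$, maps $\Psi_{z,R}$ such that $\curl\Psi_{z,R}v=v$ in $B_R(z)$ and
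\begin{equation}\label{eq.Psi}
\norm{\Psi_{z,R}v}_{H^2(\R^3)}\lesssim R^2\norm v_{H^1(B_R(z))}.
\end{equation}

\begin{prop}\label{prop.w}
There exists $w\in\cV$ such that $u-w\in\cV(\cP)$ and
\[
\norm w_2+\norm{\nabla w}_2\lesssim\kappa^2 .
\]
\end{prop}
\begin{proof}
Join two points of $\cP$ when their distance is less than $4$, and call the connected components \emph{clusters}. By counting spanning trees, the set of $(z_2,\dots,z_k)$ for which $\{0,z_2,\dots,z_k\}$ is connected has volume at most $k^{k-2}|B_4|^{k-1}$. Since $k^{k-2}/(k-1)!\leq3^k$, the Mecke formula shows that all clusters are finite when $\lambda$ is small.

\textit{Step 1: construction.} For a cluster $S=\{z\}$ set $w_S:=\curl\Psi_{z,1}u$. For a cluster $S$ of $k\geq2$ points, let $z$ be its lexicographically first point, so that $S+B_2\subset B_{4k}(z)$. Fix $\chi\in C_c^\infty(B_2;[0,1])$ with $\chi=1$ on $B_1$, and set
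\[
\chi_S:=1-\prod_{y\in S}\big(1-\chi(\cdot-y)\big),\qquad w_S:=\curl\big(\chi_S\Psi_{z,4k}u\big).
\]
We have $\norm{\chi_S}_{C^2}\lesssim k^2$, so \eqref{eq.Psi} gives $\norm{w_S}_{H^1}\lesssim k^4\norm u_{H^1(B_{4k}(z))}$.

In both cases $w_S$ is divergence-free, equals $u$ on $S+B_1$, and vanishes outside $S+B_2$. The sets $S+B_2$ are disjoint. Hence $w:=\sum_Sw_S$ is stationary, divergence-free, and equal to $u$ on every ball.

\textit{Step 2: energy.} By \eqref{eq.mt}, $\norm w_2^2+\norm{\nabla w}_2^2$ is the expected sum of $\norm{w_S}_{H^1}^2$ over the clusters whose first point lies in $Q$. By the Mecke formula and \eqref{eq.bdry}, singletons contribute at most
\[
C\lambda\,\E\norm{u^{\{0\}}}_{H^1(B_1)}^2\lesssim\kappa^4 .
\]
For $k\geq2$, we enlarge the sum to all connected $k$-point subsets of $\cP$. By \eqref{eq.crude}, $\E\norm{u^S}_{H^1(B_{4k}(z))}^2\lesssim k^7$. These clusters therefore contribute at most
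\[
C\sum_{k\geq2}\lambda^k\,\frac{k^{k-2}|B_4|^{k-1}}{(k-1)!}\,k^{15}\lesssim\lambda^2\lesssim\kappa^4 .\qedhere
\]
\end{proof}

\section{Weighted estimates for the residual}\label{sec.weight}
In this section we test the source terms of \eqref{eq.weak} against $\cV(\cX)$. Since the bed has arbitrarily large voids, the Poincar\'e inequality carries a random weight.

\subsection{Source in the fluid}

\begin{lemma}\label{lem.poincare}
For $1\leq q<2$ and $v\in\cV(\cX)$, we have $\norm v_q\lesssim\kappa^{-1}\norm{\nabla v}_2$.
\end{lemma}
\begin{proof}
\textit{Step 1: size of the voids.} Let $r_0:=\dist(0,\cX)$. A unit cube contains a point of $\cP\setminus\cZ$ with probability at least $1-e^{-\lambda}-A\lambda^2\geq\lambda/2$. These events are independent for cubes at mutual distance larger than $A$. Hence
\begin{equation}\label{eq.void}
\P[r_0>r]\lesssim\exp(-c\lambda r^3),\qquad c=c(A)>0 .
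\end{equation}

\textit{Step 2: Dyson's inequality.} Let $\vartheta(r):=3\lambda(1+\lambda r^3)^{-2}$, so that $\int_0^\infty\vartheta(r)r^2\,dr=1$. The Voronoi cell $V_z$ of $z\in\cX$ is convex. Let $r_\omega$ be its radius in the direction $\omega$. Since $v=0$ on $B_1(z)$ and $\int_1^\infty s^{-2}ds=1$, for almost every $\omega$ and $r\leq r_\omega$,
\[
|v(z+r\omega)|^2\leq\int_0^{r_\omega}|\nabla v(z+s\omega)|^2s^2\,ds .
\]
Integrating against $\vartheta(r)r^2\,dr\,d\omega$ gives $\int_{V_z}\vartheta(|x-z|)|v|^2\leq\int_{V_z}|\nabla v|^2$. By \eqref{eq.mt},
\[
\E\big[\vartheta(r_0)|v(0)|^2\big]\leq\norm{\nabla v}_2^2 .
\]
By \eqref{eq.void}, every moment of $\lambda/\vartheta(r_0)$ is bounded. H\"older's inequality now gives $\norm v_q\lesssim\lambda^{-1/2}\norm{\nabla v}_2$.
\end{proof}

\begin{prop}\label{prop.rho}
For $v\in\cV(\cX)$, we have $|\E[\rho\cdot v]|\lesssim\kappa^2\norm{\nabla v}_2$.
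\end{prop}
\begin{proof}
By stationarity,
\[
\E[\rho\cdot v]=\kappa^2\E[u_1\cdot(\sigma*\sigma*v-v)]-\kappa^2\E[u_2\cdot v].
\]
The first term is bounded by $2\kappa^2\norm{u_1}_2\norm{\nabla v}_2$, and the second by $\kappa^2\norm{u_2}_4\norm v_{4/3}$. Apply \eqref{eq.mom} and Lemma~\ref{lem.poincare}.
\end{proof}

\subsection{Source on the deleted spheres}
If $\cX=\cP$, then $\br{\nu,v}=0$ for every $v\in\cV(\cX)$. In general, the forces on the deleted spheres remain.

\begin{prop}\label{prop.nu}
For $v\in\cV(\cX)$, we have $|\br{\nu,v}|\lesssim\kappa^2\norm{\nabla v}_2$.
\end{prop}
\begin{proof}
\textit{Step 1: reduction.} Let $Y(x):=e^{-\kappa|x|}/(4\pi|x|)$ and
\[
\psi:=\sum_{z\in\cP\setminus\cX}(Y*\sigma_z)f_z .
\]
We will show that this series and its gradient converge absolutely, with
\begin{equation}\label{eq.psi}
\norm{\nabla\psi}_2\lesssim\kappa^2,\qquad\norm\psi_4\lesssim\kappa .
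\end{equation}
Then $(-\Delta+\kappa^2)\psi=\sum_{z\in\cP\setminus\cX}f_z\sigma_z$. Since $v$ vanishes on the remaining spheres, Lemma~\ref{lem.test} gives
\[
|\br{\nu,v}|=\big|\E[\nabla\psi:\nabla v]+\kappa^2\E[\psi\cdot v]\big|\leq\norm{\nabla\psi}_2\norm{\nabla v}_2+\kappa^2\norm\psi_4\norm v_{4/3}.
\]
The proposition follows from \eqref{eq.psi} and Lemma~\ref{lem.poincare}.

For $j\in\Z^3$, put $Q_j:=j+Q$ and $\gamma_j:=\sum_{z\in\cZ\cap Q_j}|f_z|$. The function $Y*\sigma$ equals $\frac{\sinh\kappa}\kappa Y$ outside $B_1$ and $e^{-\kappa}\frac{\sinh\kappa|x|}{4\pi\kappa|x|}$ inside. Hence
\begin{equation}\label{eq.g}
|\nabla^i\psi(0)|\lesssim\sum_jg_i(j)\gamma_j,\qquad g_i(j):=\br j^{-1-i}e^{-\kappa|j|/2},\qquad i=0,1 .
\end{equation}

\textit{Step 2: localization of the forces.} Fix an absolute constant $L\geq2$ such that $|M|\leq\frac1{40}$ outside $B_L$. Set
\[
X_z:=I_1\big(\mathbf 1_{\{|\cdot-z|>L\}}M(z-\cdot)e\big),\qquad N_j:=\#\big(\cP\cap(Q_j+B_L)\big).
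\]
For $z\in\cP\cap Q_j$ we have $N_j\geq1$, and so $|f_z|\lesssim N_j+(|X_z|-1)_+$. Thus $\gamma_j\lesssim\gamma_j'+\gamma_j''$, where
\[
\gamma_j':=N_j\,\#(\cZ\cap Q_j),\qquad\gamma_j'':=\sum_{z\in\cP\cap Q_j}(|X_z|-1)_+ .
\]

Each coordinate of $X_z$ has the form $I_1(g)$, with $|g|\leq\frac1{40}$ and $\lambda\int g^2\lesssim\kappa$. For $s=\pm20\log\frac1\kappa$,
\[
\log\E\exp(sI_1(g))=\lambda\int(e^{sg}-1-sg)\lesssim\kappa\,s^2e^{|s|/40}\lesssim1 .
\]
Since $20/\sqrt3>11$, this gives $\P[|X_z|>r]\lesssim\kappa^{11r}$, and hence $\E(|X_z|-1)_+^4\lesssim\kappa^{11}$. For $z\in Q_j$, the variable $X_z$ is independent of $\cP\cap Q_j$. H\"older's inequality and the Mecke formula therefore yield
\begin{equation}\label{eq.far}
\E(\gamma_j'')^4\leq\lambda\,\E\big[(1+\#(\cP\cap Q))^3\big]\,\E(|X_0|-1)_+^4\lesssim\kappa^{12}.
\end{equation}

\textit{Step 3: summation.} On $\{N_j\leq1\}$ we have $\gamma_j'\leq\#(\cZ\cap Q_j)\leq1$. On $\{N_j\geq2\}$ we have $\gamma_j'\leq N_j^2$. By Definition~\ref{def.thin}(2) and the Poisson law of $N_j$, it follows that $\E(\gamma_j')^p\lesssim\lambda^2$ for $1\leq p\leq4$.

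The family $(\gamma_j')$ has a bounded range of dependence. We split $\Z^3$ into a bounded number of sublattices, on each of which it is independent, and apply Rosenthal's inequality. Together with \eqref{eq.far}, this gives, for $p\in\{2,4\}$ and $g\geq0$,
\[
\Big\Vert\sum_jg(j)\gamma_j\Big\Vert_p\lesssim(\lambda^2+\kappa^3)\norm g_{\ell^1}+\lambda\norm g_{\ell^2}+\lambda^{2/p}\norm g_{\ell^p}.
\]
For $g_1$ and $p=2$, use $\norm{g_1}_{\ell^1}\lesssim\kappa^{-1}$ and $\norm{g_1}_{\ell^2}\lesssim1$. For $g_0$ and $p=4$, use $\norm{g_0}_{\ell^1}\lesssim\kappa^{-2}$, $\norm{g_0}_{\ell^2}\lesssim\kappa^{-1/2}$ and $\norm{g_0}_{\ell^4}\lesssim1$. In view of \eqref{eq.g}, this proves \eqref{eq.psi}.
\end{proof}

\section{Conclusion}\label{sec.end}

\subsection{The energy estimate}
By Lemma~\ref{lem.poincare}, the completion of $\cV(\cX)$ for the norm $\norm{\nabla v}_2$ embeds in $L^q(\Omega)$ for $q<2$, and the lemma extends to it. The corrector $\uu$ is the unique maximizer of \eqref{eq.K} in this completion. Define
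\[
J(v):=\E\big[2\kappa^2e\cdot v-|\nabla v|^2\big],\qquad\tilde u:=u-w\in\cV(\cP)\subset\cV(\cX).
\]
Then $J$ is maximized by $\kappa^2\uu$, and
\begin{equation}\label{eq.gap}
\kappa^4\,e\cdot\K e=J(\kappa^2\uu)=J(\tilde u)+\norm{\nabla(\kappa^2\uu-\tilde u)}_2^2 .
\end{equation}

\begin{prop}\label{prop.final}
We have $\norm{\nabla(\kappa^2\uu-\tilde u)}_2\lesssim\kappa^2$, and \eqref{eq.target} holds.
\end{prop}
\begin{proof}
\textit{Step 1: distance to the corrector.} For $v\in\cV(\cX)$, the equation for $\uu$ and \eqref{eq.weak} give
\[
\E[\nabla(\kappa^2\uu-\tilde u):\nabla v]=-\E[\rho\cdot v]+\br{\nu,v}+\E[\nabla w:\nabla v].
\]
By Propositions~\ref{prop.w}, \ref{prop.rho} and \ref{prop.nu}, the right side is $O(\kappa^2)\norm{\nabla v}_2$. The first assertion follows by density.

\textit{Step 2: energy of $\tilde u$.} Testing \eqref{eq.weak} with $u$ and using $\E[u]=e$, we find
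\[
J(u)=\kappa^2-\E[\rho\cdot u]+\br{\nu,u}.
\]
Testing it with $w$, we find
\[
J(u-w)=J(u)+2\E[\rho\cdot w]-2\br{\nu,w}-\norm{\nabla w}_2^2 .
\]
Since $w=u$ on every ball, $\br{\nu,w}=\br{\nu,u}$. Therefore
\[
J(\tilde u)=\kappa^2-\br{\nu,u}-\E[\rho\cdot u]+2\E[\rho\cdot w]-\norm{\nabla w}_2^2 .
\]
The last three terms are $O(\kappa^4)$ by \eqref{eq.rho} and Proposition~\ref{prop.w}. By \eqref{eq.log},
\[
J(\tilde u)=\kappa^2+\frac{15}{16}\kappa^4\log\frac1\kappa+O(\kappa^4).
\]
Inserting this and Step 1 into \eqref{eq.gap} proves \eqref{eq.target}.
\end{proof}

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
The estimate \eqref{eq.target} is uniform over unit vectors $e$, and $\K$ is symmetric. Hence
\[
\K^{-1}=\kappa^2\Big(1+\frac{15}{16}\kappa^2\log\kappa\Big)\id+O(\kappa^4).
\]
By \eqref{eq.kappa} and $n=\lambda(1+O(\lambda))$, we have $\kappa^2=\kappa_0^2(1+\kappa+O(\kappa^2))$, where $\kappa_0^2=6\pi n$. In particular $\kappa=\kappa_0+O(\kappa_0^2)$, and
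\[
(6\pi n\K)^{-1}=\Big(1+\kappa_0+\frac{15}{16}\kappa_0^2\log\kappa_0\Big)\id+O(\kappa_0^2).
\]
Finally, $\kappa_0^2=\frac92\phi$. Thus $\kappa_0=\frac3{\sqrt2}\phi^{1/2}$ and $\frac{15}{16}\kappa_0^2\log\kappa_0=\frac{135}{64}\phi\log\phi+O(\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.clt}]
Proposition~\ref{prop.final} and Lemma~\ref{lem.poincare} give $\norm{\kappa^2\uu-\tilde u}_1\lesssim\kappa$. We also have $\norm{u_2}_2+\norm w_2\lesssim\kappa$ and $\kappa_0^2=\kappa^2(1+O(\kappa))$. Therefore
\[
\norm{\kappa_0^2\uu-e-u_1}_1\lesssim\kappa,
\]
and it suffices to find the limit law of $\kappa^{-1/2}u_1(0)$.

Each linear functional of this vector has the form $I_1(g)$ with $|g|\lesssim\kappa^{-1/2}h$. By \eqref{eq.h}, the logarithm of its characteristic function is
\[
\lambda\int(e^{ig}-1-ig)=-\frac\lambda2\int g^2+O\Big(\kappa^{1/2}\log\frac1\kappa\Big).
\]
It remains to compute the covariance. Let $e_\xi:=e-(e\cdot\hat\xi)\hat\xi$. By Plancherel's formula, \eqref{eq.kappa}, and rescaling the frequency by $\kappa$,
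\[
\kappa^{-1}\E[u_1\otimes u_1]=t\int\Big(\frac{\sin\kappa|\xi|}{\kappa|\xi|}\Big)^2\frac{e_\xi\otimes e_\xi}{(1+|\xi|^2)^2}\,\frac{d\xi}{(2\pi)^3}.
\]
The spherical average of $e_\xi\otimes e_\xi$ is $\frac1{15}(\id+7e\otimes e)$, and $(2\pi)^{-3}\int(1+|\xi|^2)^{-2}d\xi=\frac1{8\pi}$. Since $t\to6\pi$, dominated convergence gives the limit $\frac1{20}(\id+7e\otimes e)$.
\end{proof}

\appendix
\section{Index of notation}\label{sec.index}
\begin{itemize}
\item $\cX,\cP,\cZ$: the bed, the Poisson process, and the points that may be deleted; Definition~\ref{def.thin}.
\item $n,\lambda,\phi$: the intensities of $\cX$ and $\cP$, and $\phi=4\pi n/3$.
\item $\K,\uu$: the permeability and the corrector; \eqref{eq.cell}, \eqref{eq.K}.
\item $\cV,\cV(\cX)$: stationary divergence-free fields, and those vanishing on the bed.
\item $F^S,D_z,I_1,I_2$: addition of points, Glauber derivative, and Wiener--It\^o integrals.
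\item $\kappa,t$: the inverse screening length and the screened drag; \eqref{eq.kappa}.
\item $H,M,h$: the averaged kernels and their majorant; Lemma~\ref{lem.kernel}.
\item $u,u_1,u_2$: the approximate corrector and its chaoses; \eqref{eq.u}.
\item $\nu,\rho$: the sources on the spheres and in the fluid; \eqref{eq.nurho}.
\item $w$: the boundary correction; Proposition~\ref{prop.w}.
\end{itemize}

\end{document}
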